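# Deligne's conjecture for all symmetric powers of semistable elliptic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Deligne's conjecture, with the motivic periods, for every critical value of every symmetric power $L$-function of a semistable elliptic curve over $\mathbb Q$. More generally, we treat weight 2 newforms with trivial character and no supercuspidal local component. The proof uses a cross-ratio formula for central Rankin–Selberg values, a simultaneous non-vanishing theorem, and a case of tensor product functoriality.

## 1. Introduction

Let $f$ be a non-CM newform of weight 2 and trivial character, and let $\chi$ be a Dirichlet character with Gauss sum $G(\chi)$. Call a number attached to $(f,\chi)$ *equivariant* if every $\sigma\in\mathrm{Aut}(\mathbb C)$ sends it to the number attached to $({}^\sigma f,{}^\sigma\chi)$. Let $\Omega^\pm$ be the periods of the motive of $f$, normalized so that $L(1,f\otimes\chi)/(G(\chi)\Omega^{\chi(-1)})$ is equivariant. For an elliptic curve these are the real and imaginary Néron periods.

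**Theorem A.** *Assume that no local component of $f$ is supercuspidal. For all $j\ge1$ and all $\chi$, with $\pm=(-1)^{j-1}\chi(-1)$, the number*
$$\frac{L(j,\mathrm{Sym}^{2j-1}f\otimes\chi)}{G(\chi)^j\,(2\pi i)^{-j(j-1)/2}\,(\Omega^\pm)^{j(j+1)/2}\,(\Omega^\mp)^{j(j-1)/2}}$$
*is equivariant. For all odd $j$, so is*
$$\frac{L(j+1,\mathrm{Sym}^{2j}f)}{(2\pi i)^{j+1-j(j+1)/2}\,(\Omega^+\Omega^-)^{j(j+1)/2}}.$$

The only other critical values of the untwisted symmetric powers are $L(j,\mathrm{Sym}^{2j}f)$ with $j$ odd, and these follow from the functional equation [De, §5]. Thus Deligne's conjecture [De, §7] holds for all symmetric powers of $f$. This includes every semistable elliptic curve over $\mathbb Q$.

**Previous results.** The conjecture for $\mathrm{Sym}^n$ is classical for $n=1,2$ (Manin, Shimura, Zagier, Sturm) and is known for CM forms [Bl]. Garrett and Harris studied $n=3$. Pitale, Saha and Schmidt [PSS] proved a reciprocity law for twists of $\mathrm{Sym}^4$ with an automorphic period, and pointed out the problem of relating it to Deligne's period. Morimoto obtained results for $n=4,6$ in weight at least 6.

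The strongest result is due to S.-Y. Chen, who proved the conjecture for all $n$ in weight at least 5, and for $n=3,4$ in weight at least 3; see [Ch] and its introduction. For non-CM elliptic curves I know of no earlier case with $n\ge5$.

**Method.** Like Chen, we compare $f$ with a CM form by means of cross-ratios of Rankin–Selberg values. In weight 2 the values needed are central and may vanish, and non-vanishing of character twists is open in high rank. We therefore twist by an auxiliary representation $\Sigma$ of very large rank instead of by a character. There are three main steps.

- We prove Chen's cross-ratio conjecture at the central point for tempered regular algebraic representations, without his hypothesis that the weights be far apart (Theorem 5.1). This requires a cohomological Rankin–Selberg integral in which both factors are Eisenstein series.
- We find $\Sigma$ for which finitely many prescribed central values are all non-zero (Theorem 4.1).
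- We arrange that $f\otimes\Sigma$ is automorphic (Theorem 6.1).

The hypothesis on supercuspidal components is used only in the last step. I have not been able to remove it.

## 2. Conventions

The field $F$ is $\mathbb Q$ or an imaginary quadratic field $K\subset\mathbb C$. Fix $\sigma\in\mathrm{Aut}(\mathbb C/F)$.

A *block* of weight $w$ is a cuspidal representation $\pi$ of $\mathrm{GL}_n(\mathbb A_F)$ with two properties.

- The parameter of $\pi_\infty$ restricts on $\mathbb C^\times$ to $\bigoplus z^{-p_i}\bar z^{-q_i}$, where the $p_i$ are distinct integers and $p_i+q_i=w\in\mathbb Z$. The $(p_i,q_i)$ are its *Hodge types*.
- All $\mathrm{Aut}(\mathbb C/F)$-conjugates of $\pi$ are essentially tempered at all places.

Conjugates are defined as in [Cl], through the cohomological twist $\pi|\cdot|^{(n-1)/2}$. They have the same archimedean component as $\pi$. The second property holds for polarizable $\pi$ [Ca] and passes to twists, quadratic base changes and automorphic inductions. This covers all the blocks we construct. We write $\Pi(k)=\Pi|\cdot|^k$.

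An isobaric sum of blocks is *nested* if its Hodge types can be ordered with $p_i$ strictly increasing and $q_i$ strictly decreasing. It is *pure* if, in addition, its blocks all have the same weight.

The product $\Pi\times X$ is *critical* if each of its Hodge types satisfies $\min(p,q)<0\le\max(p,q)$. Write $L(\Pi\times X)$ for the value at $s=0$ of the finite part of the $L$-function. The theorems of Jacquet–Shalika and Shahidi and the functional equation give:

**(2.1)** For a critical product of two blocks, this value is finite. It is non-zero unless the weight is $-1$, which is the central case.

If $x\ne0$ is attached to automorphic data, let $x^\sigma$ be the number attached to the conjugate data, and put $\langle x\rangle=\sigma(x)/x^\sigma$ when $x^\sigma\neq0$. For a constant, $\langle x\rangle=\sigma(x)/x$. Put
$$D(\Pi\times X)=\langle L(\Pi\times X)\rangle .$$

**Chains.** Draw a Hodge type $(p,q)$ of $\Pi$ as the *red* point $(p,-q)$. Draw a type $(r,s)$ of $X$ as the *blue* point $(-r-\frac12,s+\frac12)$. Order $\mathbb R^2$ by strict inequality in both coordinates.

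The points form a chain exactly when $\Pi$ and $X$ are nested and $\Pi\times X$ is critical. Call the pair *alternating* if the colours in this chain alternate and both ends are red.

The points of a block lie on a line $x-y=c$. The product of a red block on line $c$ and a blue block on line $c'$ has weight $c-c'-1$.

## 3. Periods of isobaric sums

Let $\Pi=\pi_1\boxplus\dots\boxplus\pi_r$ be nested of rank $N$, with blocks ordered by increasing weight, and let $G=\mathrm{GL}_{N/F}$. Identify $\Pi$ with the full induced representation.

At finite places it is a standard module, so it has a unique Whittaker functional and is isomorphic to its Whittaker model [JS]. Nestedness makes $L(1,\Pi_\infty\times\Pi_\infty^\vee)$ finite, so $\Pi_\infty$ is irreducible and generic. No two $\pi_i$ differ by a power of the norm. Hence the Eisenstein series are holomorphic at our point of the closed positive chamber and have non-zero Whittaker coefficients. They realize $\Pi$ in the space of automorphic forms.

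Let $\Pi^c=\Pi|\cdot|^k$ with $k\in\frac{N-1}2+\mathbb Z$. Put $K_\infty=\mathrm{SO}(N)$ and $b=\lfloor N^2/4\rfloor$ over $\mathbb Q$, and $K_\infty=\mathrm U(N)$ and $b=N(N-1)/2$ over $K$. There is an algebraic representation $V$, defined over $F$, such that $H^*(\mathfrak g,K_\infty;\Pi^c_\infty\otimes V)$ begins in degree $b$. In that degree each character of $\pi_0(G(F_\infty))$ occurs at most once [JLS, §1.1].

Let $\mathcal Y=G(F)\backslash G(\mathbb A_F)/K_\infty\mathbb R_{>0}U$, with $U$ a small level. Let $\overline{\mathcal Y}$ be its Borel–Serre compactification, with faces $\partial_P$ and $\partial_G=\overline{\mathcal Y}$. Let $\mathfrak m$ be the unramified Hecke eigensystem of $\Pi^c$.

**Lemma 3.1.** *For every $P$ and every $i<b$ we have $H^i(\partial_P,V)_{\mathfrak m}=0$. Moreover $H^b(\mathcal Y,V)_{\mathfrak m}=H^b(\mathfrak g,K_\infty;\Pi^c\otimes V)^U$.*

*Proof.* By Franke's theorem [Fr] for the Levi subgroup $M$ of $P$, the cohomology of $\partial_P$ is the $(\mathfrak g,K_\infty)$-cohomology of the representation induced from the automorphic forms on $M$. By Jacquet–Shalika, $\mathfrak m$ determines the cuspidal support. So every archimedean composition factor of the $\mathfrak m$-part is $\Pi^c_\infty$. This gives the vanishing.

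For $P=G$, the $\mathfrak m$-part is spanned by the Taylor coefficients of our Eisenstein series [Fr, FS]. Their constant terms identify it with $\mathrm{Ind}(\pi_1\otimes\dots\otimes\pi_r\otimes\mathrm{Sym}\,\mathfrak a^*)|\cdot|^k$, where $\mathfrak a$ is the Lie algebra of the split centre of the inducing Levi, modulo the centre of $G$. Since $H^0(\mathfrak a,\mathrm{Sym}\,\mathfrak a^*)=\mathbb C$, Delorme's lemma [BW, III.3.3] shows that its cohomology in the lowest degree is that of $\Pi^c$. ∎

Fix a non-zero $\pi_0$-eigenclass $\xi$ of degree $b$ for the Whittaker model of $\Pi^c_\infty$. It defines an isomorphism $\mathcal F$ from the Whittaker model of $\Pi_f^c$ onto an eigenspace in $\varinjlim_U H^b(\mathcal Y,V)_{\mathfrak m}$.

Let $u\in\hat{\mathbb Z}^\times$ be the value of the cyclotomic character at $\sigma$. Put ${}^\sigma W(g)=\sigma(W(tg))$, where $t=\mathrm{diag}(u^{1-N},\dots,u^{-1},1)$. By uniqueness of Whittaker functionals there is $\kappa(\Pi)\in\mathbb C^\times$ with
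$$\sigma(\mathcal F(W))=\kappa(\Pi)\,\mathcal F({}^\sigma W).$$
When we compare representations with the same archimedean component, we use the same $\xi$. For cuspidal $\Pi$ we have $\kappa(\Pi)=\langle p(\Pi)\rangle$, where $p(\Pi)$ is the usual Betti–Whittaker period. Twisting by integral powers of the norm does not change $\kappa$.

**Proposition 3.2.** *Let $(\Pi,X)$ be alternating. Assume that no product of a block of $\Pi$ and a block of $X$ has weight $0$ or $-2$. For suitable classes $\xi,\xi'$,*
$$\sigma(L(\Pi\times X))=c\,\kappa(\Pi)\,\kappa(X)\,\gamma(X)\,L({}^\sigma\Pi\times{}^\sigma X).$$
*Here $\xi,\xi'$ and $c\ne0$ depend only on the archimedean components and on $\sigma$, and $\gamma(X)$ is the value at $u^{\pm1}$ of the central character of ${}^\sigma X$.*

For cuspidal $\Pi$ this is the method of Kazhdan–Mazur–Schmidt, Mahnkopf and Raghuram. Our test vectors generalize Stevens's Eisenstein series that vanish at the cusps $0$ and $\infty$.

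*Proof.* Let $H=\mathrm{GL}_{N-1}$, $\Pi^c=\Pi|\cdot|^{(N-1)/2}$ and $X^c=X|\cdot|^{-N/2}$. Alternation is the classical branching condition for an $H$-invariant pairing of the two coefficient systems. The two bottom degrees add up to the dimension of $\mathcal Y_H=H(F)\backslash H(\mathbb A_F)/K_{H,\infty}U_H$. By [JLS, §1.6] we can choose $\xi,\xi'$ with non-zero archimedean modular symbol $Z_\infty$.

*Step 1: test vectors.* Fix two unramified finite places $v_1,v_2$. Say that a proper non-zero subspace of $N$-space has *type 1* if it lies in the span of $e_1,\dots,e_{N-1}$, and *type 2* if it contains $e_N$. Call a vector of $\Pi^c$ *special* if, for $i=1,2$, it dies in the Jacquet module at $v_i$ of the stabilizer of every subspace of type $i$. This property is preserved by $H(\mathbb A_F)$ and by $\sigma$.

At $v_1$, the bottom step of the Bernstein–Zelevinsky filtration has the required property. It consists of all compactly supported Kirillov functions, so we can make the local zeta integral a non-zero constant. At $v_2$ the same holds for the dual zeta integral, by applying $g\mapsto{}^tg^{-1}$.

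The hypothesis on weights makes the local $L$-factor at $v_1$ and the dual factor at $v_2$ finite. Using the local functional equation at $v_2$, and [JPSS, §9] at the other places, we find a special $W$ and a $W'$ for which the product $Z_f^\natural(W,W')$ of the normalized finite zeta integrals is non-zero.

*Step 2: convergence.* Let $\varphi\in\Pi^c$ be special. Let $h$ lie in a Siegel set of $H$, with torus part $(t_1,\dots,t_{N-1})$. Insert the entry $1$ after the last $t_i\ge1$. Then $h$ lies in a Siegel set of $G$ for a flag $e_1,\dots,e_i,e_N,e_{i+1},\dots,e_{N-1}$.

Every member of this flag has type 1 or 2, so the corresponding constant terms of $\varphi$ vanish at $h$. By [MW, I.2.10], $\varphi(h)$ decreases rapidly in each simple root of the flag. One torus entry equals $1$, so these roots control the norm of $h$. Thus $\varphi$ is rapidly decreasing on $H(F)\backslash H(\mathbb A_F)$.

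The condition at $v_1$ also makes $\varphi$ cuspidal on the mirabolic subgroup. The usual Fourier expansion and unfolding therefore apply, after twisting by a large power of $|\det|$ and continuing analytically. For the differential forms $\omega_W,\omega_{W'}$ we get
$$I(W,W'):=\int_{\mathcal Y_H}\omega_W\wedge\omega_{W'}=Z_\infty\,Z_f^\natural(W,W')\,L(\Pi\times X).\tag{3.1}$$
Here integration is normalized by a rational Haar measure on $H(\mathbb A_{F,f})$, and fixed measure constants are absorbed in $Z_\infty$.

*Step 3: rationality.* Boundary hypersurfaces of $\overline{\mathcal Y}$ are represented by pairs $(B,g)$, with $B$ a subspace of $F^N$ and $g\in G(\mathbb A_{F,f})$. Let $\mathcal Z$ be the union of the closed hypersurfaces that have a representative for which $g_{v_i}^{-1}B$ has type $i$, for $i=1$ or $2$. It is stable under the Hecke operators away from $v_1,v_2$ and the level. By Step 2, the map $\mathcal Y_H\to\overline{\mathcal Y}\smallsetminus\mathcal Z$ is proper.

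Consider the forms on $\mathcal Y$ that, in corner coordinates and together with their derivatives, have polynomial growth and vanish to infinite order along $\mathcal Z$. They are the sections of a complex of fine sheaves on $\overline{\mathcal Y}$. Near $\mathcal Z$ this complex is exact, by integrating in a transverse coordinate starting from $\mathcal Z$. Elsewhere the usual Poincaré lemma applies. So the complex computes $H^*(\overline{\mathcal Y},\mathcal Z;V)$.

The constant term estimate puts $\omega_W$ in this complex. Hence $\omega_W=\omega_0+d\eta$, where $\omega_0$ vanishes near $\mathcal Z$ and $\eta$ is rapidly decreasing on $\mathcal Y_H$. By Stokes' theorem, $I(W,W')$ is the topological pairing of $[\omega_W]\in H^b(\overline{\mathcal Y},\mathcal Z;V)_{\mathfrak m}$ with $\mathcal F(W')$. This pairing commutes with $\sigma$.

Intersections of the hypersurfaces in $\mathcal Z$ are unions of components of faces. Lemma 3.1 and the Mayer–Vietoris spectral sequence give $H^{b-1}(\mathcal Z,V)_{\mathfrak m}=0$. So the relative class is determined by $\mathcal F(W)$, and
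$$\sigma(I(W,W'))=\kappa(\Pi)\kappa(X)\,I({}^\sigma W,{}^\sigma W').$$

Finally, each finite zeta integral is a Laurent series whose coefficients are finite sums of values of $WW'$ times rational numbers. A change of variables shows that $Z_f^\natural$ commutes with $\sigma$ up to the factor $\gamma(X)$. Now apply (3.1). ∎

We also need the following form of the product formula for isobaric periods, which goes back to Mahnkopf; compare [GL, Ch].

**Proposition 3.3.** *Over $K$, let $\Pi,\Pi'$ be pure of weight $w$, with the same archimedean component and central character. Let $A$ be pure of weight $w-2$, with $A\boxplus\Pi$ nested. Then*
$$\frac{\kappa(A\boxplus\Pi)}{\kappa(A\boxplus\Pi')}=\frac{\kappa(\Pi)}{\kappa(\Pi')}\cdot\frac{D(A\times\Pi^\vee(1))}{D(A\times\Pi'^\vee(1))}.$$

*Proof.* By induction in stages, $A\boxplus\Pi$ consists of Eisenstein series $E_h$ induced from $A\otimes\Pi$ on a maximal parabolic $P$. Restrict the class of $E_h$ to $\partial_P$, and project to the Hecke eigensystem of $A\otimes\Pi$ on the Levi subgroup. This operation commutes with $\sigma$ and leaves only the term $h$ of the constant term.

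The Kostant and Künneth decompositions are rational over $K$. By Delorme's lemma, the result is a non-zero archimedean constant times $(\mathcal F_A\otimes\mathcal F_\Pi)\circ h_f$.

The finite Whittaker function of $E_h$ is $L^S(1,A\times\Pi^\vee)^{-1}$ times the product of the Jacquet integrals at $S$ and the normalized spherical functions elsewhere. On sections supported in the big cell, the Jacquet integrals are finite sums. So they commute with $\sigma$, up to values of the central characters at $u$.

It follows that $\kappa(A\boxplus\Pi)$ equals $\kappa(A)\kappa(\Pi)D(A\times\Pi^\vee(1))$ times a factor that is the same for $\Pi$ and $\Pi'$. ∎

## 4. Simultaneous non-vanishing

Call integers $b_1>\dots>b_n>0$ *$C$-spread* if $0,b_n,\dots,b_1$ are at mutual distance at least $C$. In this section $G=\mathrm{Sp}_{2n/\mathbb Q}$, and "generic" refers to the character occurring in (4.1) below.

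**Theorem 4.1.** *Let $\tau=\tau_1\boxplus\dots\boxplus\tau_r$ be a representation of $\mathrm{GL}_n(\mathbb A_{\mathbb Q})$. Assume that the $\tau_i$ are tempered and cuspidal, with central characters of finite order, and that the $2r$ representations $\tau_i,\tau_i^\vee$ are distinct. Let $S$ be a finite set of primes and let $\ell_0\notin S$ be a prime. For $\ell\in S$ let $\pi_\ell^0$ be a tempered generic representation of $G(\mathbb Q_\ell)$, at least one of them supercuspidal.*

*There is $C$ such that, for every $C$-spread $(b_i)$, there is a generic cuspidal representation $\pi$ of $G(\mathbb A)$ with these properties:*

1. *$\pi_\infty$ is a discrete series with infinitesimal character $(b_i)$.*
2. *For $\ell\in S$, $\pi_\ell$ lies in the Bernstein component of $\pi^0_\ell$.*
3. *Outside $S\cup\{2,\ell_0\}$, $\pi$ is unramified wherever $\tau$ is.*
4. *$L(\frac12,\pi\times\tau_i)\ne0$ for all $i$.*

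The approximation argument in the proof goes back to Burger–Sarnak and Prasad [Pr]. Harris and W. Zhang [Zh] used it for unitary periods. We apply it to the product of a theta series and an Eisenstein series.

*Proof.* Let $\omega$ be the Weil representation of the metaplectic group $\widetilde G$ on $\mathcal S(\mathbb A^n)$, with theta series $\theta_\Phi$. Let $E_h(g,s)$ be the genuine Siegel Eisenstein series induced from $\tau|\det|^{s-1/2}$. It is holomorphic at $s=\frac12$, where we write it as $E_h$. Let $h^W$ be the Whittaker coefficient of $h$ on the Levi subgroup.

For $\varphi$ in a cuspidal representation $\pi$, the integral of Gelbart and Piatetski-Shapiro [GPS], [GRS, Ch. 10] is
$$\int_{G(\mathbb Q)\backslash G(\mathbb A)}\varphi\,\theta_\Phi\,E_h(\cdot,s)=\int_{U(\mathbb A)\backslash G(\mathbb A)}W_\varphi(g)\,\omega(g)\Phi(e_n)\,h_s^W(g)\,dg,\tag{4.1}$$
where $U$ is the maximal unipotent subgroup. The unfolding uses only the cuspidality of $\varphi$. The unramified factor is $L(s,\pi\times\tau)/L(2s,\tau,\mathrm{Sym}^2)$.

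*Local step.* At $s=\frac12$ put $F_v(g)=\omega(g)\Phi_v(e_n)h_v^W(g)$. Since $\tau_v$ is tempered,
$$|F_v(tk)|\ll\delta_B(t)^{1/2}\,|t_1\cdots t_n|^{1/2}\,(1+\|\log t\|)^d,$$
with rapid decay when any simple root is large. So $F_v$ is square integrable on $U\backslash G$. Its pairing with tempered Whittaker functions converges absolutely, and still does for $s$ near $\frac12$.

The pairing with a given tempered generic representation is not identically zero. To see this, take $h_v$ supported in the big cell and concentrated near $1$, and concentrate $\Phi_v$ near $e_n$. The pairing reduces to an integral of $W$ against a Whittaker function of $\tau_v$ over the mirabolic subgroup. The Kirillov model of $\tau_v$ contains all compactly supported smooth functions (see [Ja] for $v=\infty$). So identical vanishing would force $W(1)=0$ for every $W$.

Let $\pi_\infty^0$ be the generic discrete series with infinitesimal character $(b_i)$. For $v\in S'=S\cup\{\infty\}$ choose $F_v$ pairing non-trivially with $\pi^0_v$. There is then a function $\alpha=\prod_{v\in S'}\alpha_v$ such that
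$$x\mapsto\int_{G_{S'}}\alpha(g)F_{S'}(xg)\,dg\quad\text{is not identically zero.}\tag{4.2}$$
Here $\alpha_\infty$ is a $K_\infty$-finite matrix coefficient of $\pi^0_\infty$, and each $\alpha_\ell\in C_c^\infty$ belongs, under right translation, to the Bernstein component of $\pi^0_\ell$.

*Global step.* Outside $S'$ choose data with $h^W(1)\ne0$ and $\Phi(e_n)\ne0$, unramified at the places in (3), and with $\Phi_{\ell_0}(-e_n)=0$.

At this level, $h\mapsto E_h$ and $h\mapsto h^W$ are continuous for some archimedean Sobolev norm. The group acts on the Sobolev completion with polynomial growth, and $E_h$ and $\theta_\Phi$ have polynomial growth. None of the exponents depends on $(b_i)$. For large $C$, the coefficient $\alpha_\infty$ decays faster than any prescribed power of $\|g\|^{-1}$ [Mi]. So all the integrals below converge.

The map $h\mapsto E_h$ is injective, also on the Sobolev completion. Indeed, the cuspidal datum has trivial stabilizer in the Weyl group, so $h$ can be read off from the constant term.

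Put
$$\Psi(x,y)=\int_{G_{S'}}\alpha(g)\,\theta_\Phi(xg)\,E_h(yg)\,dg.$$
Suppose that $\Psi=0$. Take the Fourier coefficient in $x$ belonging to $\pm e_n$, and use injectivity in $y$. For $x\in\widetilde G_{S'}$ this gives
$$\int\alpha(g)\,\omega(xg)\Phi_{S'}(e_n)\,(g\cdot h)\,dg=0.$$
Evaluating the Whittaker coefficient of this section at $x$ contradicts (4.2). So $\Psi\ne0$.

The function $\Psi$ is continuous and left $G(\mathbb Q)$-invariant in $y$. By strong approximation, $\Psi(x,xk)\ne0$ for some $x$ and some $k\in\widetilde G(\mathbb Q_{\ell_0})$. Replacing $h$ by $k\cdot h$, we may assume that $\Psi(x,x)\ne0$.

Extend $\alpha$ to $G(\mathbb A)$ by the characteristic function of a compact open subgroup that fixes $\theta_\Phi E_h$ and is maximal at the places in (3). The Poincaré series $\varphi(g)=\sum_{\gamma\in G(\mathbb Q)}\alpha(x^{-1}\gamma g)$ is a cusp form. Its integral against $\theta_\Phi E_h$ is a non-zero multiple of $\Psi(x,x)$. So (4.1) is non-zero at $s=\frac12$ for some irreducible constituent $\pi$. This $\pi$ is generic and satisfies (1)–(3).

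The transfer of $\pi$ to $\mathrm{GL}_{2n+1}$ [CKPSS] is a sum of self-dual blocks. Hence $\pi$ is tempered everywhere, and the local integrals are holomorphic at $\frac12$. By Shahidi's theorem, $L(s,\tau,\mathrm{Sym}^2)$ does not vanish at $s=1$. Therefore $L(\frac12,\pi\times\tau)\ne0$, which gives (4). ∎

An *auxiliary representation* of rank $m=2n+1$, exponents $(b_i)$ and sign $\eta=(-1)^e$ is a pure $\Sigma$ over $\mathbb Q$ with archimedean parameter $\mathrm{sgn}^e\oplus\bigoplus\mathrm{Ind}(z/\bar z)^{b_i}$. We often omit base change to $K$ from the notation.

**Corollary 4.2.** *Let $M_1,\dots,M_r$ be pure of weight $-1$, over $\mathbb Q$ or $K$. Let $m$ be odd and larger than a bound depending only on their ranks. For either sign and all sufficiently spread exponents, there is an auxiliary $\Sigma$ of rank $m$ with $L(M_i\times\Sigma)\ne0$ for all $i$.*

*Proof.* Induce the $M_i$ to $\mathbb Q$ and list their distinct cuspidal constituents, normalized to be unitary. Add Dirichlet characters to reach rank $n$. Twist by a Dirichlet character $\chi_1$ whose square is ramified at a new prime, and call the result $\tau$.

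Apply Theorem 4.1, let $\Sigma_0$ be the transfer of $\pi$, and put $\Sigma=\Sigma_0\otimes\chi_1$. The parity of $\chi_1$ is free, so both signs occur. ∎

## 5. The cross-ratio formula

**Theorem 5.1.** *Let $\Pi,\Pi',X,X'$ be pure over $F$, with $\Pi_\infty\cong\Pi'_\infty$ and $X_\infty\cong X'_\infty$. Assume that $\Pi\times X$ is critical, of weight different from $0$ and $-2$. Then $L(\Pi\times X)$ vanishes if and only if $L({}^\sigma\Pi\times{}^\sigma X)$ does. If none of the four values vanishes, then*
$$D(\Pi\times X)\,D(\Pi'\times X')=D(\Pi\times X')\,D(\Pi'\times X).$$

*Proof.* We construct $A$ and $B$ such that $(\Pi\boxplus A,X\boxplus B)$ satisfies the hypotheses of Proposition 3.2, and such that every factor of the four $L$-values that involves $A$ or $B$ is non-zero. This suffices. The proposition then shows that non-vanishing is preserved by $\sigma$, and likewise by $\sigma^{-1}$. Applied to the four enlarged pairs it gives the formula, because all the extra factors cancel.

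Let the red and blue points lie on the lines $c_1$ and $c_2$, so that $|c_1-c_2|\ne1$. Put
$$c_3=\min(c_1,c_2)-2,\qquad c_4=\max(c_1,c_2)+2,\qquad d=c_4-c_3+4.$$
The *height* of $(x,y)$ is $(x+y)/2$. Two points on these four lines are comparable if their heights differ by more than $(c_4-c_3)/2$. A *gap* is a pair of consecutive points of the same colour. It is *short* if their heights differ by less than $d$.

*Short gaps over $K$.* If $P<P'$ is a short gap, then $P+(\frac12,\frac12)$ has the opposite colour and lies between $P$ and $P'$. Choose a Hecke character $\lambda$ with the corresponding Hodge type. Adjoin $\Sigma_K\otimes\lambda$ in that colour, where $\Sigma$ is auxiliary.

Take the exponents of $\Sigma$ so spread that the other new points lie beyond the existing chain, at height distance at least $d$ from it and from each other. By Corollary 4.2 we can also require non-vanishing against every block of the opposite colour already on the same line, including those of $\Pi'$ or $X'$. Against the other line, non-vanishing follows from (2.1).

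This removes one short gap and creates none. Repeat until none remains.

*Long gaps over $K$.* Near the middle of each remaining gap insert a single Hecke character of the opposite colour. Put red characters on line $c_3$ and blue ones on line $c_4$. If an end of the chain is blue, add a red character on line $c_3$ far beyond it. All the new products have weight at most $-3$, so their values are non-zero.

*The case $F=\mathbb Q$.* The chain is symmetric under $(x,y)\mapsto(-y,-x)$. Suppose that it has no point of height $0$, and let $P$ be its last point of negative height, say of height $-t$. Insert $P+(t,t)$ by adjoining, in the colour of that point, a Tate twist of an auxiliary representation chosen as above.

The gaps now come in symmetric pairs. Fill them with the automorphic inductions of the representations used over $K$. Filling a short gap by a point at height $t$ creates new gaps of length $2t$, at heights as large as we please. If these are short, filling them creates only long gaps. So the process terminates. ∎

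## 6. Tensor products

**Theorem 6.1.** *Let $f$ be as in Theorem A. In Corollary 4.2 one can also require that $f\otimes\Sigma$ be automorphic: there is a block of rank $2m$ whose Galois representations are $\rho_f\otimes r_\Sigma$.*

We adapt the method of Newton and Thorne [NT], who propagate automorphy along the eigencurve. For forms of level one, tensor products were treated by another method in [AD].

Call a point of a $p$-adic cuspidal eigencurve *good* if:

- it is classical, of weight $k\ge2$ and slope less than $k-1$;
- the two characters in its Weil–Deligne representation at $p$ are distinct;
- it has no CM, or has CM by $\mathbb Q(\sqrt{-15})$.

Two newforms are *linked at $p$* if twists of them give good points on one irreducible component. Let $g_0$ be a form of weight 3 and level 15 induced from an unramified Hecke character of $\mathbb Q(\sqrt{-15})$. It has no supercuspidal component.

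**Lemma 6.2.** *A finite chain of links joins $g_0$ to $f$.*

*Proof.* Start from either form, and let $p$ be an odd prime dividing its level. If a twist is unramified at $p$, pass to that twist. Otherwise a twist gives a good point, on choosing the refinement of smaller slope.

A component through this point has Zariski open image in weight space. By Coleman's classicality theorem it contains infinitely many forms of large weight, bounded slope and level prime to $p$, accumulating at a point. It is not a CM component, because the starting form either has no CM or has CM by a field ramified at $p$. So one of these forms is good and has no CM.

Inertial types away from $p$ are constant on the component, so no supercuspidal component appears. Repeating the step, we reach a non-CM form of 2-power level.

A twist of this form gives a good point of the 2-adic eigencurve of tame level one. Only the distinctness of the two roots in level one needs comment. Level one eigenforms are Eisenstein modulo 3, so $a_2$ is not a 3-adic unit, and $a_2^2\ne2^{k+1}$.

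By [BK], the part of this cuspidal eigencurve over the annulus $|8|<|w|<1$ is a disjoint union of copies $X_i$, $i\ge1$, of the annulus. Here $1+w$ is the value of the weight character at 5, and the slope on $X_i$ is $i\,v_2(w)$. Every irreducible component contains some $X_i$.

For $i\ne i'$, consider the point of $X_i$ with weight $i+i'+1$ and character of conductor 8. It has slope $i$, so it is classical. Its twist by that character has slope $i'$ and lies on $X_{i'}$. It has no CM, since $i\ne i'$. Both points are good, so they join the two components. ∎

**Choice of $\Sigma_0$.** Fix such a chain, and take $\tau$ as in Corollary 4.2. Let $T$ contain $2$, $\ell_0$, the link primes, and the primes where $\tau$ or a form in the chain ramifies.

Choose a prime $t\notin T$ with $t\equiv1\pmod{2n}$. Choose a prime $q\notin T$ that has order $2n$ modulo $t$ and splits in every quadratic field unramified outside $T$. In Theorem 4.1 impose the following conditions.

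(a) The spread of the exponents exceeds all the weights in the chain.

(b) At each link prime $p$, the inertial characters of $\Sigma_0$ are $1,\theta_1^{\pm1},\dots,\theta_n^{\pm1}$. Every product $\prod\theta_i^{e_i}$, with $|e_i|\le4$ not all zero, has larger conductor than the characters of the good points used at $p$.

(c) At $q$ the parameter is $\mathrm{Ind}\,\theta\oplus\nu$. Here $\theta$ is a character of $\mathbb Q_{q^{2n}}^\times/q^{\mathbb Z}$ of order $t$, and $\nu$ is the unramified quadratic character.

The parameter in (c) is discrete and takes values in $\mathrm{SO}_m$, so it comes from a generic supercuspidal representation [JiS].

Let $p$ be a link prime and $r$ the $p$-adic Galois representation of $\Sigma_0$. Then $r$ is irreducible. Otherwise (c) gives it a quadratic character as a summand, unramified outside $T$ and non-trivial at $q$. This contradicts the choice of $q$.

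Moreover $r$ stays irreducible on the closed normal subgroup generated by inertia at $q$. Inertia fixes exactly one line, so the constituent containing that line is self-dual of odd dimension. The other constituents are its conjugates, so they are also self-dual of odd dimension. Each then contains a vector fixed by inertia, whose image is cyclic of odd order. Hence there is only one constituent.

Let $L=K_0K_1$, where $K_0,K_1$ are imaginary quadratic fields with coprime discriminants in which all primes of $T\cup\{q\}$ split. For a good form $g$, the representation $\rho_g$ is unramified at $q$ and irreducible over $L(\zeta_{p^\infty})$. Therefore
$$\rho_g\otimes r\text{ is irreducible over }L(\zeta_{p^\infty}).\tag{6.1}$$

**Triangulations.** By (b), $r$ is trianguline at $p$, with distinct smooth characters. Some isotropic flag of eigenlines is opposite to the Hodge flag, because the Weyl translates of the big cell cover the flag variety of $\mathrm{SO}_m$. After permuting and inverting the $\theta_i$, this gives a non-critical triangulation in the order $\theta_1,\dots,\theta_n,1,\theta_n^{-1},\dots,\theta_1^{-1}$.

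Tensor it with the non-critical triangulation of a good point, whose smooth characters are $\chi_1,\chi_2$. Use the order $\theta_1\chi_1,\theta_1\chi_2,\theta_2\chi_1,\dots$. By (a), the result is a non-critical triangulation of the $(\varphi,\Gamma)$-module $\mathbf D$ of $\rho_g\otimes r$. Let $(\delta_1,\dots,\delta_{2m})$ be its parameter.

By (b), the smooth part of a product of some of the $\delta_a$ determines the exponent of each $\theta_i$. An initial segment is determined by these exponents and its length, except for a choice between $\chi_1$ and $\chi_2$ in its last term. Since $\chi_1\ne\chi_2$, the smooth part of $\delta_1\cdots\delta_i$ occurs only once in $\wedge^i\mathbf D$. With $\mathcal R$ the Robba ring, it follows that
$$\dim\mathrm{Hom}\big(\mathcal R(z^{-k}\delta_1\cdots\delta_i),\wedge^i\mathbf D\big)=\begin{cases}1,&k=0,\\0,&k>0.\end{cases}\tag{6.2}$$

**Lemma 6.3.** *If $g,g'$ are consecutive forms in the chain and $g\otimes\Sigma_0$ is automorphic, then so is $g'\otimes\Sigma_0$.*

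*Proof.* Let $p$ be the link prime. Let $\mathcal E$ be the reduced eigenvariety, of suitable tame level, of the definite unitary group in $2m$ variables for $L/L^+$ that is quasi-split at all finite places. We use the following standard facts.

- $\mathcal E$ is equidimensional of dimension $4m$. It is closed in the space of pairs consisting of a polarized pseudocharacter and a parameter at $p$ [NT, I, §2].
- At each point with irreducible Galois representation, $\mathrm{Hom}(\mathcal R(\delta_1\cdots\delta_i),\wedge^i\mathbf D)\ne0$ for all $i$. If these spaces are lines and come from a triangulation with parameter $\delta$, that triangulation extends to a neighbourhood [KPX, Be]. The same holds on the eigencurve.
- A non-classical point of dominant locally algebraic weight has a companion point. The companion has the same Galois representation and the same smooth characters, with two adjacent weights exchanged (see the proof of [Che, Prop. 4.2]).

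Let $\mathcal C$ be the component of the eigencurve that gives the link, with good points $y,y'$. The characters $\det\rho_x/\det\rho_y$, for $x\in\mathcal C$, factor through the cyclotomic $\mathbb Z_p$-extension. Transfer embeds its Galois group, with finite index, in that of the $\mathbb Z_p$-extension of $K_0$ unramified outside one prime above $p$.

So, after replacing $\mathcal C$ by a finite irreducible normal cover, there is a family of characters $\mu_x$ of $G_L$, algebraic at $y$ and $y'$, such that $r_x=\rho_x\otimes r\otimes\mu_x$ has the polarization required on $\mathcal E$. Together with the tensor product parameters, this maps $\mathcal C$ to the ambient space of $\mathcal E$. By hypothesis and descent to the unitary group, $y$ maps to a classical point $z\in\mathcal E$.

Let $R^{\rm tri}$ be the ring of polarized trianguline deformations of $r_y$. By (6.2) it surjects onto $\widehat{\mathcal O}_{\mathcal E,z}$. A first-order trianguline deformation with constant weights is de Rham, by non-criticality [BC, Prop. 2.3.4]. By purity it then lies in $H^1_f(L^+,\mathrm{ad}\,r_y)$.

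Thorne [Th] proves that this group vanishes for polarized automorphic representations that are irreducible over $L(\zeta_{p^\infty})$. This applies by (6.1). So the tangent space of $R^{\rm tri}$ has dimension at most $4m$, and $R^{\rm tri}=\widehat{\mathcal O}_{\mathcal E,z}$.

The family $r_x$ is trianguline near $y$. Hence the formal neighbourhood of $y$ maps into $\mathcal E$. Since $\mathcal E$ is closed and $\mathcal C$ is irreducible, all of $\mathcal C$ maps into $\mathcal E$.

The image of $y'$ is classical, because a companion point would contradict the case $k>0$ of (6.2). Thus $r_{y'}$ is automorphic. Untwisting and soluble descent [BLGGT, §2.2] finish the proof. ∎

*Proof of Theorem 6.1.* The product $g_0\otimes\Sigma_0$ is automorphic, by quadratic base change and automorphic induction. Automorphy is a statement about Satake parameters, so it does not depend on $p$. Apply Lemma 6.3 along the chain, and then twist $\Sigma_0$ to $\Sigma$. ∎

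## 7. Proof of Theorem A

Let $K=\mathbb Q(i)$ or $\mathbb Q(\sqrt{-3})$, with quadratic character $\varepsilon$. The two groups $\mathrm{Aut}(\mathbb C/K)$ generate $\mathrm{Aut}(\mathbb C)$, so we may assume that $\sigma$ fixes $K$.

Let $E_0/\mathbb Q$ have CM by $K$, with Hecke characters $\psi,\psi'$ of types $(1,0),(0,1)$. Both its periods lie in $K^\times\Omega_0$, where $\Omega_0$ is the real period.

Let $S_n=\mathrm{Sym}^nf$, which is a block by [NT], and let $T_n=\mathrm{Sym}^nE_0$. Both are pure of weight $n$, with the same archimedean component and central character. Put
$$Q_\pm=\frac{\langle\Omega^\pm\rangle}{\langle\Omega_0\rangle},\qquad Q=Q_+Q_-,\qquad R_n(X)=\frac{D(S_n\times X)}{D(T_n\times X)}.$$

Deligne's conjecture for Hecke characters [Bl] gives, whenever the value is non-zero,
$$D(T_{2j-1}\times\chi(j))=\big\langle G(\chi)^j(2\pi i)^{-j(j-1)/2}\Omega_0^{j^2}\big\rangle.\tag{7.1}$$
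We also use Rohrlich's theorem [Ro1]: a newform of even weight has non-zero central value after all but finitely many twists of $p$-power conductor.

### 7.1. The case n = 1

**Lemma 7.1.** *Let $X$ be pure of weight $-2$, with $L(S_1\times X)L(T_1\times X)\ne0$. Over $K$, we have $R_1(X)=Q$ if $X$ has the Hodge type $(-1,-1)$, and $R_1(X)=1$ otherwise. Over $\mathbb Q$, if $X=\Sigma(1)$ with $\Sigma$ auxiliary of sign $\eta$, then $R_1(X)=Q_\eta$.*

*Also $R_1(\lambda)=1$ for every Hecke character $\lambda$ of $K$ such that $S_1\times\lambda$ is critical of weight at most $-3$.*

*Proof.* Suppose that $S_1\times\lambda$ is critical and $\lambda$ is not of type $(-1,-1)$. Then the theta series of $\lambda$ has weight greater than 2. In Shimura's theorem on Rankin products [Sh], the period is then the same for $f$ and for $E_0$. So $R_1(\lambda)=1$ whenever both values are non-zero. For a Dirichlet character $\chi$, the definition of the periods gives $R_1(\chi(1))=Q_{\chi(-1)}$ over $\mathbb Q$, and $R_1(\chi(1))=Q$ over $K$.

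By Theorem 5.1 we may replace $X$ by a sum of such characters (or their inductions) with the same archimedean component, provided that the new central values are non-zero. For the type $(-1,-1)$, Rohrlich's theorem provides such a character.

For any other type, [Ro2] gives $\lambda$ with $L(S_1\times\lambda)\ne0$. Take a large prime $p$ split in $K$, so that the theta series of $\lambda$ is ordinary. Hida's bounded measure [Hi] interpolates the values $L(S_1\times\lambda\chi)$. It is non-zero at $\chi=1$, since the Euler factor there is non-zero by purity. So $L(S_1\times\lambda\chi)\ne0$ for almost all $\chi$ of $p$-power order and conductor. Rohrlich's theorem gives the same for $L(T_1\times\lambda\chi)$. ∎

### 7.2. A recursion over K

Call a pure $X$ over $K$ *$n$-admissible* if:

- $S_1\otimes X$ is automorphic and pure;
- $S_n\times X$ is critical, and either it has weight $-1$, or it has weight at most $-3$ and $X$ is a character;
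- $L(S_k\times X\psi^a\psi'^b)\,L(T_k\times X\psi^a\psi'^b)\ne0$ for all $k,a,b\ge0$ with $k+a+b=n$.

**Proposition 7.2.** *If $X$ is $n$-admissible, then $R_n(X)=Q^e$. Here $e=\sum a(n+1-a)$, summed over the Hodge types $(-a,*)$ of $X$ with $1\le a\le n$.*

*Proof.* The case $n=0$ is trivial, and $n=1$ is Lemma 7.1. For $n\ge2$, apply Theorem 5.1 to $S_{n-1},T_{n-1}$ and $S_1\otimes X,T_1\otimes X$. Use
$$S_{n-1}\otimes S_1=S_n\oplus S_{n-2}\psi\psi',\qquad T_k=\bigoplus_{a+b=k}\psi^a\psi'^b.$$
Admissibility makes all four values non-zero, and we obtain
$$R_n(X)\,R_{n-2}(X\psi\psi')=R_{n-1}(X\psi)\,R_{n-1}(X\psi')\prod_{a+b=n-1}R_1(X\psi^a\psi'^b).$$
The inductive hypothesis applies to every factor except the first. A Hodge type $(-a,*)$ with $a\notin[1,n]$ contributes nothing to them. One with $1\le a\le n$ contributes to $R_n(X)$ the exponent
$$(a-1)(n+1-a)+a(n-a)+1-(a-1)(n-a)=a(n+1-a).\qquad∎$$

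### 7.3. Odd symmetric powers

Put $n=2j-1$, $\eta=\chi(-1)$, $S=S_n(j)$ and $T=T_n(j)$. If $L(S\times\chi)=0$, then the conjugate value also vanishes, by Theorem 5.1. So assume that it is non-zero.

By Rohrlich's theorem, choose an even character $\chi'$ such that $T'=T\otimes\chi'$ satisfies $L(T'\times\chi)\ne0$. Then choose $\chi''$ of sign $\eta$ with $L(T\times\chi'')L(T'\times\chi'')\ne0$.

We need an auxiliary $\Sigma$ of sign $\eta$, and a pure $Y$ of weight 0 over $K$, with the following properties.

1. $S_1\otimes\Sigma$ is automorphic, and the exponents of $\Sigma$ exceed $4n$.
2. $\Sigma$ has non-zero central value against $T'$, and against all $S_k\psi^a\psi'^b$ and $T_k\psi^a\psi'^b$ of weight $-1$ with $k\le n$ and $|a|,|b|\le2n$.
3. $Y(j)$ is $n$-admissible, and $L(T'\times Y)\ne0$.
4. $\Sigma_\infty\cong(\chi\boxplus\mathrm{Ind}\,Y)_\infty$.

To construct them, fix a large odd $m'$ and put $m=2m'+1$. Let $C>4n$ be a spread for which Theorem 6.1 gives (1) and (2) in rank $m$. Choose a Hecke character $\lambda$ of type $(C,-C)$.

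Theorem 6.1 gives an auxiliary $\Sigma'$ of rank $m'$, with $3C$-spread exponents, such that $Y=\Sigma'_K\otimes\lambda$ satisfies (3). This is legitimate because the lower bound for $m'$ depends only on ranks, and not on $\lambda$. The positive exponents of $\mathrm{Ind}\,Y$ are $C$-spread. Choose $\Sigma$ with exactly these exponents.

Put $v_i=R_{2i-1}(\Sigma(i))$, computed over $\mathbb Q$, and $\eta_i=(-1)^{i-1}\eta$. Lemma 7.1 gives $v_1=Q_\eta$.

For $2\le i\le j$, apply Theorem 5.1 over $\mathbb Q$ to $S_{2i-2},T_{2i-2}$ and $S_1\otimes\Sigma(i),T_1\otimes\Sigma(i)$. We have
$$T_1=\mathrm{Ind}\,\psi,\qquad T_{2i-2}=\varepsilon^{i-1}(1-i)\oplus\bigoplus_{a=1}^{i-1}\mathrm{Ind}(\psi^a\psi'^{-a})(1-i).$$
Using Proposition 7.2 and Lemma 7.1, we obtain
$$v_iv_{i-1}=R_{2i-2}(\Sigma_K\psi(i))\cdot R_1(\Sigma\varepsilon^{i-1}(1))\cdot\prod_{a=1}^{i-1}R_1(\Sigma_K\psi^a\psi'^{-a}(1))=Q^{i(i-1)}Q_{\eta_i}.$$
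By induction,
$$v_j=Q^{j(j-1)/2}\,Q_{\eta_j}^{\,j}.\tag{7.2}$$

Now apply Theorem 5.1 to $(S,T';\Sigma,\chi\boxplus\mathrm{Ind}\,Y)$ and to $(T,T';\Sigma,\chi''\boxplus\mathrm{Ind}\,Y)$, and divide one identity by the other. Proposition 7.2 gives $R_n(Y(j))=1$, so
$$D(S\times\chi)=v_j\,\frac{D(T'\times\chi)\,D(T\times\chi'')}{D(T'\times\chi'')}.$$
Substitute (7.1) and (7.2), and use that $\langle G(\chi)\rangle$ is multiplicative in $\chi$. With $\pm=\eta_j$ this gives
$$D(S\times\chi)=\big\langle G(\chi)^j(2\pi i)^{-j(j-1)/2}(\Omega^\pm)^{j(j+1)/2}(\Omega^\mp)^{j(j-1)/2}\big\rangle,$$
which is the first assertion of Theorem A.

### 7.4. Even symmetric powers

All representations are now over $K$. Put $P=\Omega^+\Omega^-$.

**Step 1: the period of $S_n$.** For $1\le a\le n$, use Theorem 6.1 to choose an $n$-admissible
$$X_a=\Sigma_K^{(a)}\psi^{-a}\psi'^{\,a-n-1}.$$
Take the exponents of all the $\Sigma^{(a)}$ large and far from one another, and let $B=\boxplus X_a$. One blue point of $B$ lies between each two consecutive red points of $S_n$. The other blue points are far away.

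Just beyond each distant blue point, insert a red character of weight $n-2$. Let $A$ be the sum of these characters. Then $(A\boxplus S_n,B)$ is alternating. Propositions 3.2 and 7.2 give
$$\frac{\kappa(A\boxplus S_n)}{\kappa(A\boxplus T_n)}=\prod_aR_n(X_a)=Q^{n(n+1)(n+2)/6}.$$
For each character $\lambda$ in $A$, the twist $\lambda(n+1)$ is $n$-admissible, and $R_n(\lambda(n+1))=1$. Since $S_n^\vee=S_n(n)$, Proposition 3.3 yields
$$\kappa(S_n)/\kappa(T_n)=Q^{n(n+1)(n+2)/6}.\tag{7.3}$$

**Step 2: the Rankin–Selberg constant.** The pair $(S_n,S_{n-1}(n))$ is alternating, with trivial coefficient systems. For any pair with the same archimedean components, let $\mathcal P(\Pi,X)=c\,\kappa(\Pi)\kappa(X)\gamma(X)$ be the factor in Proposition 3.2. It is defined even when the $L$-value vanishes.

We have $T_n\otimes T_{n-1}(n)=\bigoplus_{j=1}^nT_{2j-1}(j)$. Twist $T_{n-1}$ by a Dirichlet character of $p$-power order for which the central value is non-zero. This changes $\kappa$ and $\gamma$ only by $p$-power roots of unity. By (7.1),
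$$\mathcal P(T_n,T_{n-1}(n))=\Big\langle\prod_{j=1}^n(2\pi i)^{-j(j-1)}\Omega_0^{2j^2}\Big\rangle$$
up to a $p$-power root of unity. Using two different primes $p$, the equality is exact. With (7.3) we get
$$\mathcal P(S_n,S_{n-1}(n))=\Big\langle\prod_{j=1}^n(2\pi i)^{-j(j-1)}P^{j^2}\Big\rangle.\tag{7.4}$$

**Step 3: Asai values.** Let $\Pi$ be a block of rank $N$ whose unitary twist is conjugate self-dual and cohomological for trivial coefficients. Let $\mathcal A(\Pi)=L(1,\Pi,\mathrm{As}^{(-1)^N})$, computed for that unitary twist. We use two known results.

- The ratio $\kappa(\Pi)/\langle\mathcal A(\Pi)\rangle$ is the same for all such $\Pi$ of rank $N$. This is [GHL, Thm. 7.1]; see [GL] for the equivariant form.
- For two such representations, of ranks $n+1$ and $n$, the number
$$\frac{L(\Pi\times X)}{\mathcal A(\Pi)\mathcal A(X)}\prod_{i=1}^{n+1}L(i,\varepsilon^i)$$
is equivariant, where $L(\Pi\times X)$ is the central value [DZ, Thm. A].

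The archimedean hypothesis made in [GHL] holds for trivial coefficients. The invariant functional is integration over $\mathrm{SO}(N)$ in the induced model. It is applied to the projection of $\bigwedge_{\alpha>0}(E_\alpha-E_{-\alpha})$ to the minimal $\mathrm U(N)$-type. This vector is $\mathrm{SO}(N)$-fixed and has a non-zero component of highest weight $2\rho$, so the value is non-zero.

There is at least one such pair with $L(\Pi\times X)\ne0$, by the argument of [Pr, Zh]. Take an automorphic representation of a definite $\mathrm U(n+1)$ that is trivial at infinity and supercuspidal at a split prime $v$. Its component at $v$ has a supercuspidal quotient on restriction to $\mathrm{GL}_n(\mathbb Q_v)$. Take a non-zero vector in that Bernstein component.

By weak approximation, some translate of this vector away from $v$ is non-zero at $1$. It therefore has a non-zero period against a representation of $\mathrm U(n)$ that is trivial at infinity and supercuspidal at $v$. Both base changes are cuspidal, and their central value is non-zero by [BPLZZ].

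The first result says that $\mathcal P(\Pi,X)/\langle\mathcal A(\Pi)\mathcal A(X)\rangle$ is the same for all such pairs; note that $\gamma(X)=1$ for them. The second result, applied to the pair just constructed, evaluates this constant. Since $L(i,\varepsilon^i)$ lies in $K^\times(2\pi\sqrt{-1})^i$, we obtain for all such pairs
$$\langle\mathcal A(\Pi)\mathcal A(X)\rangle=\langle2\pi i\rangle^{(n+1)(n+2)/2}\,\mathcal P(\Pi,X).\tag{7.5}$$

**Step 4: conclusion.** Put $x_j=L(j+1,\mathrm{Sym}^{2j}f\otimes\varepsilon^{j+1})$, an $L$-value over $\mathbb Q$. Decomposing the symmetric and exterior squares of $\mathrm{Sym}^n$ gives $\mathcal A(S_n)=x_0x_1\cdots x_n$. Also $\langle x_0\rangle=\langle2\pi i\rangle$.

Combine (7.4) and (7.5), and divide the identity for $n$ by the identity for $n-1$. For $n=1$, divide by $\langle x_0\rangle$. This gives
$$\langle x_nx_{n-1}\rangle=\big\langle(2\pi i)^{2n+1-n^2}P^{n^2}\big\rangle.$$
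By induction,
$$\langle x_j\rangle=\big\langle(2\pi i)^{j+1-j(j+1)/2}P^{j(j+1)/2}\big\rangle.$$
For odd $j$ the twist by $\varepsilon^{j+1}$ is trivial, so this is the second assertion of Theorem A. ∎
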